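\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\nc}{\newcommand}
\nc{\RR}{\mathbb R}\nc{\NN}{\mathbb N}
\nc{\ggo}{\mathfrak g}\nc{\kg}{\mathfrak k}\nc{\mg}{\mathfrak m}
\nc{\ngo}{\mathfrak n}\nc{\ug}{\mathfrak u}\nc{\zg}{\mathfrak z}
\nc{\tg}{\mathfrak t}\nc{\ag}{\mathfrak a}\nc{\qg}{\mathfrak q}
\nc{\rg}{\mathfrak r}\nc{\sg}{\mathfrak s}\nc{\vg}{\mathfrak v}
\nc{\hg}{\hat{\mathfrak g}}\nc{\hk}{\hat{\mathfrak k}}\nc{\hK}{\hat K}
\nc{\R}{\mathcal R}\nc{\F}{\mathcal F}\nc{\E}{\mathcal E}
\nc{\W}{\mathcal W}\nc{\Sc}{\mathcal S}
\nc{\la}{\langle}\nc{\ra}{\rangle}
\nc{\Ric}{\operatorname{Ric}}\nc{\scal}{\operatorname{scal}}
\nc{\tr}{\operatorname{tr}}\nc{\ad}{\operatorname{ad}}
\nc{\rad}{\operatorname{rad}}\nc{\vol}{\operatorname{vol}}
\nc{\Lie}{\operatorname{Lie}}\nc{\SO}{\mathrm{SO}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
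\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{teointro}{Theorem}
\renewcommand{\theteointro}{\Alph{teointro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[A Lorentzian Alekseevskii theorem]{A Lorentzian Alekseevskii theorem for arbitrary transitive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A homogeneous Einstein metric of negative scalar curvature defines a spatially homogeneous vacuum spacetime which expands forever by dilations. We prove that the topological conclusion of the Alekseevskii conjecture does not depend on this self-similarity. In every dimension $n\geq 3$ and for every transitive group, unimodular or not, a spatially homogeneous vacuum spacetime has infinite lifetime if and only if its slices are covered by $\RR^n$. The obstruction persists in the presence of matter such as dust, radiation or a collisionless gas.
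\end{abstract}

\maketitle

\section{Introduction}

The Alekseevskii conjecture \cite[7.57]{Bes} asserts that a connected homogeneous Riemannian manifold with $\Ric(g)=-g$ is diffeomorphic to $\RR^n$. Arroyo and Lafuente \cite{AL} verified it for $n\leq 8$ with five possible exceptions, and obtained results up to $n=10$ for non-semisimple transitive groups. B\"ohm and Lafuente \cite{BL23} then proved it in all dimensions, and also for expanding Ricci solitons. Their theorem has recently been extended to Einstein manifolds with cocompact symmetry by Martinez Wagner \cite{MW}, and to immortal homogeneous Ricci flows by Chen, Chen and Zhu \cite{CCZ}.

In this article we extend it to the Einstein equations of general relativity. A \emph{spatially homogeneous spacetime} is a Lorentzian manifold
\[
 \big((t_-,t_+)\times M^n,\ \mathbf g=-dt^2+g(t)\big),\qquad n\geq 3,
\]
where $M$ is connected and all the metrics $g(t)$ are invariant under one transitive Lie group $G$. Its \emph{lifetime} is $t_+-t_-$. The cone $-dt^2+t^2g$ is Ricci-flat (\emph{vacuum}) precisely when $\Ric(g)=-(n-1)g$. The Alekseevskii conjecture therefore concerns a very special class of vacuum spacetimes of infinite lifetime. Our first result covers all of them.

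\begin{teointro}\label{thmA}
Consider a spatially homogeneous vacuum spacetime, defined on its maximal interval $(t_-,t_+)$.
\begin{itemize}
\item[(i)] If the universal cover of $M$ is not diffeomorphic to $\RR^n$, then the lifetime is finite, and the mean curvature of the slices decreases strictly from $+\infty$ to $-\infty$.
\item[(ii)] Otherwise, either the spacetime is static and flat, or, after possibly reversing time, $t_+=\infty$ and the mean curvature is always positive.
\end{itemize}
\end{teointro}

Part (ii) is a standard consequence of \cite{BB}, and the content of the theorem is part (i). We prove it in the presence of matter. Let $\R$ be the Ricci tensor of $\mathbf g$ and $T=\R-\frac12(\tr\R)\mathbf g$ its stress-energy tensor. We ask that in every orthonormal frame $e_0,\dots,e_n$ with $e_0$ timelike,
\begin{equation}\tag{E}\label{E}
 |T(e_i,e_j)|\leq T(e_0,e_0),\qquad
 \sum_{j=1}^r\R(e_j,e_j)\leq\R(e_0,e_0)\quad(0\leq r\leq n-2).
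\end{equation}
The first inequality is the dominant energy condition, and the case $r=0$ of the second is the strong energy condition. Condition \eqref{E} holds whenever $T$ is positive semidefinite with $\tr T\leq 0$, as one sees from $\R=T-\frac{\tr T}{n-1}\mathbf g$. This includes dust, radiation and collisionless matter.

\begin{teointro}\label{thmB}
If a spatially homogeneous spacetime satisfies \eqref{E} and has infinite lifetime, then the universal cover of $M$ is diffeomorphic to $\RR^n$.
\end{teointro}

Nothing is assumed about $G$ or its isotropy. In particular $G$ need not be unimodular. This matters for the comparison with the Alekseevskii conjecture, since the solvable groups carrying negative Einstein metrics are never unimodular. Some condition beyond the dominant and strong ones is necessary, as the static spacetime $\RR\times S^n$ shows.

For $n=3$ the relevant spaces are $S^3$ and $S^2\times\RR$, and one recovers the known homogeneous cases of the recollapse conjecture of Barrow, Galloway and Tipler \cite{BGT}; see \cite{Ren}. The case of $S^3$ is the theorem of Lin and Wald \cite{LW}. Their hypothesis on the matter, the dominant energy condition and non-negative average pressure, is weaker than \eqref{E}, and we do not know whether it suffices in Theorem \ref{thmB}. The question of recollapse for homogeneous models in higher dimensions is raised by G\"odeke and Rendall \cite{GR}.

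The proof rescales a solution of infinite lifetime until it produces an expanding Ricci soliton, to which we apply \cite{BL23}. We thus use the Alekseevskii conjecture and do not give a new proof of it. There are three main steps.

First, curvature bounds are not available, and rescaled solutions may oscillate rapidly. We show that they subconverge after enlarging the isotropy by a torus, and that the oscillations become matter satisfying \eqref{E}. This is a homogeneous instance of the backreaction studied in \cite{Bur,GW,Lot}.

Second, we need a monotone quantity. It is built from Lauret's weights \cite{Lau} and the associated weighted volume, introduced for the Ricci flow in \cite{BL18}. For unimodular groups it is a weighted version of the reduced volume of \cite{And,FM}. For non-unimodular groups a term of the wrong sign appears. We overcome it by minimizing over observers boosted in the direction of the mean curvature vector (Proposition \ref{nonuni}).

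Third, the Levi factor of $G$ might degenerate in the limit. We prevent this by choosing the rescaling times according to the volume of balls in a reductive quotient of $G$. The device of taking a limit with maximal symmetry and then a second limit comes from \cite{BL18}. Weighted volumes and enlargement of the isotropy are also used in \cite{CCZ}.

Section \ref{structure} contains the algebraic preliminaries and Section \ref{limits} the compactness results. The monotone quantities are constructed in Sections \ref{secuni} and \ref{secnonuni}, and the main theorems are proved in Section \ref{proofs}.

\section{Structure of spatially homogeneous spacetimes}\label{structure}

\subsection{The equations}

A \emph{pair} $(\ggo,K)$ consists of a compact connected group $K\subset\SO(n)$ and a Lie bracket on $\ggo=\kg\oplus\mg$, $\mg=\RR^n$. The bracket is required to extend that of $\kg$ and the action of $\kg$ on $\mg$, and its Killing form $B$ to satisfy $B(\kg,\mg)=0$. A \emph{metric} is a $K$-invariant inner product $g$ on $\mg$. These data define a locally homogeneous Riemannian manifold, and every simply connected homogeneous one arises in this way.

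Let $\mu$ be the $\mg$-component of the bracket on $\mg$, and put $\ad_\mg X=\mu(X,\cdot)$. Define the $K$-fixed vector $H\in\mg$ by $g(H,X)=\tr\ad X$, and set $h=|H|$. We write $S(E)=\frac12(E+E^t)$ and $E\cdot\mu=E\mu-\mu(E\,\cdot,\cdot)-\mu(\cdot,E\,\cdot)$, and $\{e_j\}$ always denotes a $g$-orthonormal basis. By \cite[7.38]{Bes}, the Ricci operator is $\Ric=\Ric^*-S(\ad_\mg H)$, where
\begin{equation}\label{ric}
 \tr(\Ric^*E)=\tfrac14\la E\cdot\mu,\mu\ra-\tfrac12\sum_jB(Ee_j,e_j),
 \qquad |\mu|^2=\sum_{i,j}|\mu(e_i,e_j)|^2 .
\end{equation}
These formulas hold for any $K$-invariant complement of $\kg$.

For a curve of metrics define $L$ by $g'=2g(L\,\cdot,\cdot)$, and let $\theta=\tr L$. The Ricci tensor of $-dt^2+g(t)$ is given by
\begin{align}
 \R(\partial_t,\partial_t)&=-\theta'-|L|^2,\label{R00}\\
 \R(\partial_t,X)&=\tr(L\ad_\mg X)-g(LH,X),\label{R0X}\\
 \R_\mg&=L'+\theta L+\Ric,\label{RXX}
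\end{align}
where $\R_\mg$ is the spatial part, viewed as an endomorphism. Consequently,
\begin{equation}\label{constraint}
 2T(\partial_t,\partial_t)+|L|^2=\theta^2+\scal .
\end{equation}
A \emph{solution} is a locally $C^{1,1}$ curve of metrics for which \eqref{E} holds almost everywhere. Solutions satisfy $\theta'\leq-|L|^2\leq-\theta^2/n$, so $\theta\geq0$ if they are defined on $[t_0,\infty)$.

Observe that if $\R(\xi,\xi)=0$ for a timelike $\xi$, then $\R=0$. Indeed, \eqref{E} gives $\R\leq0$ on $\xi^\perp$, hence $T(\xi,\xi)\leq0$, hence $T=0$. In particular a solution with $\theta\equiv0$ is a constant Ricci-flat metric. Such a metric is flat, because it is locally isometric to a homogeneous space \cite{Spi}, and Ricci-flat homogeneous spaces are flat \cite{AK}.

Let $\tilde G$ be the simply connected group with Lie algebra $\ggo$, and $\tilde K$ its connected subgroup with Lie algebra $\kg$. Let $\kappa(\ggo)$ be the dimension of a maximal compact subgroup of $\tilde G$. It depends only on $\ggo/\rad\ggo$.

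\begin{lemma}\label{topology}
If $\tilde K$ is closed, then $\tilde G/\tilde K$ is diffeomorphic to $\RR^n$ if and only if $\dim[\kg,\kg]=\kappa(\ggo)$.
\end{lemma}

\begin{proof}
Let $C\subset\tilde K$ be the compact connected subgroup with Lie algebra $[\kg,\kg]$. If $\tilde G/\tilde K$ is contractible, then $\tilde K$ is homotopy equivalent to $\tilde G$. Thus $\tilde K=C\times\RR^j$, and comparing top homology gives $\dim C=\kappa(\ggo)$. Conversely, if $C$ is maximal compact, then $\tilde G/C$ and $\tilde K/C$ are contractible, and so is $\tilde G/\tilde K$. The isotropy in its connected isometry group is then maximal compact, so it is diffeomorphic to $\RR^n$.
\end{proof}

\subsection{Weights}

Consider a nilpotent Lie algebra with a flag $\ngo=\ngo_1\supsetneq\dots\supsetneq\ngo_{r+1}=0$ and numbers $0<b_1<\dots<b_r$. Given an inner product, let $b$ be the endomorphism equal to $b_j$ on $\ngo_j\cap\ngo_{j+1}^\perp$. If $\ngo=0$ we set $b_r=0$. For a subquotient $V$ of an inner product space, $\vol(V)$ denotes the volume of a fixed basis of $V$ in the induced inner product.

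\begin{theorem}[{\cite[\S2]{Lau}}]\label{lauret}
Every nilpotent Lie algebra has such a flag, invariant under all derivations, and such numbers, with the following properties:
\begin{itemize}
\item[(i)] $[\ngo_i,\ngo_j]\subset\sum_{b_l\geq b_i+b_j}\ngo_l$;
\item[(ii)] $\tr b^2=\tr b$ and $b_r\leq1+\dim\ngo-\tr b$;
\item[(iii)] $\tr(bD)=\tr D$ for every derivation $D$;
\item[(iv)] $\prod_j\vol(\ngo_j/\ngo_{j+1})^{1-b_j}$ is bounded away from zero on any set of inner products in which the bracket has bounded norm.
\end{itemize}
\end{theorem}

Let us translate from the notation of \cite{Lau}. If $\ngo$ is abelian, then $b=I$. Otherwise $b=I+\beta/|\beta|^2$, where $\beta$ labels the stratum of the bracket. Since $\beta$ is a convex combination of matrices $E_{ll}-E_{ii}-E_{jj}$, we have $\tr\beta=-1$ and $\beta\leq I$, which gives (ii). The associated graded bracket has norm at most that of the bracket, and it is semistable for the subgroup $H_\beta$ \cite[Propositions 2.12 and 2.14]{Lau}. After accounting for scaling, this is (iv).

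A \emph{weighted ideal} of a pair $(\ggo,K)$ is a nilpotent ideal $\ngo$ with a flag of ideals of $\ggo$ and numbers satisfying (i) and (ii). Since $B(\ngo,\ggo)=0$, we have $\ngo\subset\mg$. Given a metric, we extend $b$ by zero on $\mg\cap\ngo^\perp$. If $be_i=\beta_ie_i$, then \eqref{ric} gives
\begin{equation}\label{positive}
 \tr(\Ric^*b)=\tfrac14\sum_{i,j,l}(\beta_l-\beta_i-\beta_j)\,g(\mu(e_i,e_j),e_l)^2 .
\end{equation}
Every term is non-negative, by (i) and because the $\ngo_j$ are ideals.

The next proposition is the only place where \cite{BL23} is used. Its first two parts belong to the structure theory of \cite{LL,AL}, and we prove them in the form we need.

\begin{proposition}\label{soliton}
Suppose that a pair with a weighted ideal has a metric such that
\begin{equation}\label{soleq}
 \Ric^*=-c\,(I-b)+\lambda^2P_H,\qquad c>0,\quad\lambda\in\RR,
\end{equation}
where $P_H$ is the orthogonal projection onto $\RR H$. Then:
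\begin{itemize}
\item[(i)] $\ggo=\ug\ltimes\ngo$ for a reductive subalgebra $\ug\supset\kg$;
\item[(ii)] if $Z\in\zg(\ug)$ and $\ad Z$ has imaginary spectrum, then $Z\in\kg$;
\item[(iii)] $\dim[\kg,\kg]=\kappa(\ggo)$.
\end{itemize}
\end{proposition}

\begin{proof}
If $H\neq0$, replace $\ggo$ by $\ggo\ltimes\RR$, where $X$ acts on $\RR$ by $\lambda h^{-1}\tr\ad X$. Declare the new line orthogonal to $\mg$ and add it to $\ngo$ with weight $1$. By \eqref{ric}, this subtracts $\lambda^2P_H$ from $\Ric^*$, and $\Ric^*$ vanishes on the new line. The subalgebra $\ug$ defined below is unchanged, and elements with imaginary spectrum act trivially on the line. We may therefore assume $\Ric^*=-c(I-b)$.

(i) Now $\tr(\Ric^*b)=0$, so all terms in \eqref{positive} vanish. Thus $b$, extended by zero on $\kg$, is a derivation of $\ggo$. Let $\tilde b$ be given by Theorem \ref{lauret} for the nilradical of $\ggo$. Then $\tr(b\tilde b)=\tr b=|b|^2$, while \eqref{positive} for $\tilde b$ gives $\tr(b\tilde b)\geq\tr\tilde b=|\tilde b|^2$. Hence $b=\tilde b$, and $\ngo$ is the nilradical. The kernel $\ug$ of the derivation $b$ is isomorphic to $\ggo/\ngo$, so it is reductive.

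(ii) Write $Z=J+X$ with $J\in\kg$ and $X\in\mg$. Both components commute with $\kg$. The map $D=\ad Z|_\mg$ satisfies $D\cdot\mu=0$, commutes with $b$ and $K$, and vanishes on $\mg\cap\ug$. So $[D,D^t]$ takes values in $\ngo$, and \eqref{ric} yields
\[
 0=\tr\big(\Ric^*[D,D^t]\big)=\tfrac14|D^t\cdot\mu|^2 .
\]
As $D^tX=0$, it follows that $D^t$ commutes with $\ad_\mg X$, and hence with $D=J+\ad_\mg X$. Being normal with imaginary spectrum, $D$ is skew-symmetric, and so is $\ad_\mg X$. Then \eqref{ric} gives
\[
 -c|X|^2=g(\Ric^*X,X)=\tfrac14\sum_{i,j} g(\mu(e_i,e_j),X)^2\geq0,
\]
so $X=0$.

(iii) The closure of $\tilde K$ lies in the closed subgroup with Lie algebra $\ug$, and has the same compact adjoint image as $\tilde K$. Its Lie algebra is therefore contained in $\ug\cap(\kg+\zg(\ggo))$, which equals $\kg$ because $\zg(\ggo)\subset\ngo$. So $\tilde K$ is closed. Moreover, $\Ric=-cI+S(cb-\ad_\mg H)$, and $cb-\ad H$ is a derivation vanishing on $\kg$. Thus $\tilde G/\tilde K$ is a homogeneous expanding Ricci soliton. Every such space is diffeomorphic to a Euclidean space \cite[Corollary B]{BL23}, and Lemma \ref{topology} applies.
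\end{proof}

\section{Limits of rescaled solutions}\label{limits}

Fix a pair $(\ggo,K)$. Along a sequence of rescaled metrics the structure constants of $\ggo$ may be unbounded. We will see that their unbounded part consists of rotations, which can be absorbed into the isotropy.

\begin{definition}\label{model}
A \emph{model} for a sequence of metrics $g_i$ on $(\ggo,K)$ consists of:
\begin{itemize}
\item a compact connected group $\hK$ with $K\subset\hK\subset\SO(n)$ and $\hk=\kg\oplus\tg$, where $\tg$ is central;
\item pairs $(\hg_i,\hK)$ whose brackets converge to that of a pair $(\hg_\infty,\hK)$;
\item linear maps $A_i:\mg\to\tg$ such that $\kg\oplus\{X+A_i(X):X\in\mg\}$ contains $[\hg_i,\hg_i]$, and isomorphisms of $\ggo$ with these ideals which are the identity on $\kg$.
\end{itemize}
We use the resulting identifications $\ggo/\kg=\hg_i/\hk=\RR^n$. We require that $g_i$ converge to the standard inner product, and that
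\begin{equation}\label{fast}
 |d\chi\circ A_i|\to\infty\quad\text{for every non-trivial character $\chi$ of the torus $\hK/K$.}
\end{equation}
\end{definition}

\subsection{Averaging}

Fix a model and omit the index $i$. The symbols $\mu$ and $B$ now refer to $\hg_i$. The map $A$ is $\hK$-invariant and vanishes on the span $\mg_1$ of $\tg\cdot\mg$, because $[\hk,\mg]\subset\ggo\cap\mg=\ker A$. In the complement $\{X+A(X)\}$, the bracket and Killing form of $\ggo$ are
\begin{equation}\label{split}
 \mu+A^\wedge\quad\text{and}\quad B(X,Y)+\tr A(X)A(Y),
\end{equation}
where $A^\wedge(X,Y)=A(X)Y-A(Y)X$. The vector $H$ is the same for $\ggo$ and $\hg_i$.

A bar denotes the average over $\hK$. For a $K$-invariant inner product $g$ put
\[
 \delta=|g-\bar g|,\qquad \Sigma(X)=S(A(X)),\qquad \W(g)=\sum_jA(e_j)e_j .
\]
Note that $\W$ is linear in $g^{-1}$. The estimates below are uniform in $i$ and for $g$ in a compact set.

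\begin{lemma}\label{expansion}
We have $\delta=o(1)|\Sigma|$ as $i\to\infty$, and $\Ric_g-\Ric_g^*=O(1+|\Sigma|)$. If $\W(g)=0$, then for bounded $E$ commuting with $\hK$,
\[
 \tr(\Ric^*_gE)=\tr(\Ric^*_{\bar g}E)-\sum_j\la\Sigma(Ee_j),\Sigma(e_j)\ra+O\big(\delta(1+|\Sigma|^2)\big),
\]
and the same holds with $\Ric$ in place of $\Ric^*$. Here the curvature of $g$ is computed in $(\ggo,K)$, and that of $\bar g$ in $(\hg_i,\hK)$.
\end{lemma}

\begin{proof}
The form $g(\Sigma(X)\cdot,\cdot)$ equals $-\frac12A(X)\cdot g$. Decomposing $g$ into weight vectors of $\hK/K$ and using \eqref{fast} gives $\delta=o(1)|\Sigma|$. It also follows that the tensor $g(\Sigma(\cdot)\cdot,\cdot)$ has average zero. Hence any complete contraction of $\Sigma$ with $g^{\pm1}$ and bounded $\hK$-invariant tensors is $O(\delta|\Sigma|)$.

Since $A(X)$ takes values in $\mg_1$,
\begin{equation}\label{perp}
 A(X)Y=2\Sigma(X)Y\qquad\text{for }Y\perp_g\mg_1 .
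\end{equation}
This applies to $Y=H$. So the contribution of $A^\wedge$ to $S(\ad_\mg H)$ is $O(|\Sigma|)$, and its trace against $E$ is $O(\delta|\Sigma|)$.

Now insert \eqref{split} in \eqref{ric}, using $E\cdot A^\wedge=-(A\circ E)^\wedge$. The terms without $A$ give $\tr(\Ric^*_{\bar g}E)+O(\delta)$. The terms linear in $A$ are multiples of $\la C^\wedge,\sigma\ra$ with $C\in\{A,A\circ E\}$ and $\sigma\in\{\mu,E\cdot\mu\}$. From $B(\tg,\mg)=0$ we get $\tr(J\sigma(X,\cdot))=0$ for $J\in\tg$. Therefore
\[
 \la C^\wedge,\sigma\ra=4\sum_j\tr\big(S(C(e_j))\,\sigma(e_j,\cdot)\big)=O(\delta|\Sigma|).
\]
The quadratic terms are
\[
 -\sum_j\la\Sigma(Ee_j),\Sigma(e_j)\ra+\tfrac12\sum_{j,l}g\big(A(Ee_j)e_l,A(e_l)e_j\big).
\]
Choose the basis adapted to $\mg_1$. Only vectors $e_j,e_l\perp\mg_1$ contribute to the last sum. By \eqref{perp}, replacing the pairing $g$ by $\bar g$ changes it by $O(\delta|\Sigma|^2)$. The elements of $\tg$ commute and are $\bar g$-skew, so the sum then becomes $\bar g(\W(g),\sum_jA(Ee_j)e_j)=0$.
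\end{proof}

\begin{proposition}\label{limit}
Let $g_i(t)$, $t\geq0$, be smooth solutions with $\theta_i(0)$ bounded, and suppose that $(g_i(0))$ has a model. Then, along a subsequence, $L_i$ and $\R_i$ are locally uniformly bounded, and $g_i$ and $\theta_i$ converge locally uniformly to a solution on $(\hg_\infty,\hK)$ and its mean curvature.
\end{proposition}

\begin{proof}
It suffices to work on an interval $[0,\tau]$. As $\int|L_i|^2\leq\theta_i(0)$, the metrics stay in a compact set.

\emph{Step 1: the gauge.} Let $V$ be the space of $K$-fixed vectors in $\mg_1$. Then $\W(g)\in V$, and $\W$ vanishes on $\hK$-invariant metrics. On $V$ put $P_i=(-\sum_jA_i(\epsilon_j)^2)^{1/2}$, where $\{\epsilon_j\}$ is the standard basis. By \eqref{fast}, $P_i^{-1}\to0$. The tensors $P_i^{-1}A_i(\cdot)|_V$ subconverge to a tensor $A_0$ with skew-symmetric values and $-\sum_jA_0(\epsilon_j)^2=I$.

For $x\in V$, the vector $P_i^{-1}x$ lies in $\ggo$ and commutes with $\kg$. The automorphism $\exp\ad(P_i^{-1}x)$ of $\ggo$ acts on $\ggo/\kg$ as
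\[
 \varphi_i(x)=\exp\big(\mu(P_i^{-1}x,\cdot)-P_i^{-1}A_i(\cdot)x\big).
\]
The maps $\Phi_i(g,x)=P_i^{-1}\W(\varphi_i(x)_*g)$ converge smoothly. At a $\hK$-invariant $g$ and $x=0$ they vanish, and the $x$-derivative of the limit is $-\sum_jA_0(e_j)^2$, which is invertible. By the implicit function theorem there are $\delta_0>0$ and smooth functions $x_i(g)=O(\delta)$, defined for $\delta\leq\delta_0$ and large $i$, with $\Phi_i(g,x_i(g))=0$.

\emph{Step 2: bounds.} Consider the largest interval $[0,\tau_i]\subset[0,\tau]$ on which $\delta(g_i)\leq\delta_0$. Let $g,L,\R$ denote the images of $g_i,L_i,\R_i$ under $\varphi_i(x_i)$, where $x_i=x_i(g_i(t))$. If $\delta_0$ is small, then \eqref{constraint} and Lemma \ref{expansion} with $E=I$ give
\[
 2T(\partial_t,\partial_t)+|L|^2+\tfrac12|\Sigma|^2\leq C .
\]
Thus $L$, $\Sigma$ and $\R$ are bounded, and $g-\bar g=o(1)$. Equation \eqref{R0X} reads
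\begin{equation}\label{mom}
\begin{split}
 \R(\partial_t,X)={}&\tr(L\mu(X,\cdot))-g(LH,X)\\
 &+\la L,\Sigma(X)\ra-\sum_jg(A(e_j)X,Le_j).
\end{split}
\end{equation}
As $A(e_j)^t=2\Sigma(e_j)-A(e_j)$, the vector $\sum_jA(e_j)Le_j$ is bounded. Differentiating $\Phi_i=0$ in $t$ gives
\[
 \partial_x\Phi_i\cdot x_i'=2P_i^{-1}\sum_jA(e_j)Le_j=o(1).
\]
Since $x_i\to0$ at $t=0$, we conclude that $\varphi_i(x_i)\to I$ in $C^1$. In particular $\delta(g_i)=o(1)$, so $\tau_i=\tau$ for large $i$. Moreover, $g'=2g(L\,\cdot,\cdot)$ and \eqref{RXX} hold for the transformed data up to errors $o(1)$.

Testing \eqref{RXX} against the endomorphisms $E$ of Lemma \ref{expansion} shows that $\bar L'$ is bounded. Along a subsequence, $g$ and $\bar L$ therefore converge uniformly to a $C^{1,1}$ curve $g_\infty$ of $\hK$-invariant metrics and to its operator $L_\infty$.

\emph{Step 3: the limit equation.} Let $\R^w$ and $\Pi$ be subsequential weak-$*$ limits of the $\hK$-averages of $\R$ and of the quadratic forms
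\[
 a\,\partial_t+X\longmapsto|a(L-\bar L)-\Sigma(X)|^2 ,
\]
respectively. We have $|L|^2=|\bar L|^2+|L-\bar L|^2+o(1)$. If $X$ is $\hK$-fixed, the last sum in \eqref{mom} vanishes and $\la\bar L,\Sigma(X)\ra=o(1)$. Passing to the limit in \eqref{R00}, \eqref{mom} and \eqref{RXX}, and using Lemma \ref{expansion}, we find that the Ricci tensor of $-dt^2+g_\infty$ is $\R^w+\Pi$.

Condition \eqref{E} defines a closed convex cone, invariant under isometries, so $\R^w$ satisfies it. Since $\Pi$ is positive semidefinite, it remains to show that its Lorentzian trace vanishes. That is, we must show that $|\Sigma|^2-|L-\bar L|^2\to0$ weakly.

Let $\gamma=g^{-1}$ and $\gamma_\sigma=\bar\gamma+\sigma(\gamma-\bar\gamma)$ for $0\leq\sigma\leq1$. The metric $\gamma_\sigma^{-1}$ satisfies $\W=0$, and its tensor $\Sigma$ is $\sigma\Sigma+o(1)$. By Lemma \ref{expansion},
\[
 \tr\Ric^*_{\gamma_\sigma^{-1}}=\tr\Ric^*_{\bar g}-\sigma^2|\Sigma|^2+o(1),
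\]
uniformly in $\sigma$. After multiplication by $\det\gamma_\sigma$, the error is a polynomial in $\sigma$ of bounded degree, so we may differentiate at $\sigma=1$. By \eqref{ric} this gives
\[
 \tr(\Ric^*_gE)=-2|\Sigma|^2+o(1),\qquad E:=I-\bar\gamma g .
\]
Here $E=o(1)$ and $E'=2(\bar L-L)+o(1)$. Hence \eqref{RXX} yields
\[
 (\tr LE)'=2|\Sigma|^2-2|L-\bar L|^2+o(1).
\]
Since $\tr LE\to0$ uniformly, the claim follows.
\end{proof}

\subsection{Existence of models}

The \emph{size} of a pair is $|\mu|+|\mu_\kg|^{1/2}$, where $\mu_\kg$ is the isotropy component of the bracket on $\mg$. Multiplying the metrics by $\sigma^2$ and renormalizing the basis divides both the size and $A_i$ by $\sigma$.

\begin{proposition}\label{enlarge}
Let $g(t)$, $t\geq t_0$, be a smooth solution with $\theta>0$. Let $t_i\geq t_0$ and $\theta_i=\theta(t_i)$.
\begin{itemize}
\item[(i)] Suppose that $\sigma_i/\theta_i\to\infty$ and that $(\sigma_i^2g(t_i))$ has a model with $[\mg,\mg]\neq0$ in $\hg_\infty$. Then a subsequence of $(\theta_i^2g(t_i))$ has a model whose group has dimension larger than $\dim\hK$.
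\item[(ii)] In any case, a subsequence of $(\theta_i^2g(t_i))$ has a model.
\end{itemize}
\end{proposition}

\begin{proof}
(i) By Proposition \ref{limit}, the solutions $\sigma_i^2g(t_i+t/\sigma_i)$ subconverge to a solution with $\theta\equiv0$, which is flat. Thus $\hg_\infty$ is a transitive subalgebra of $\mathfrak{so}(n)\ltimes\RR^n$, and $\mg=\{(\Lambda X,X)\}$ for a linear map $\Lambda$.

We recall the structure of such subalgebras. Let $\vg$ be the ideal of translations and $\kg^+\simeq\hg_\infty/\vg$ the algebra of linear parts. The compact Lie algebra $\kg^+$ acts transitively on $\RR^n/\vg$ by Euclidean motions. Its semisimple part is an ideal with a fixed point, so it acts trivially. A transitive abelian algebra of Euclidean motions consists of translations. Hence $\kg^+$ annihilates $\vg^\perp$, and $\hk$ is an ideal of $\kg^+$ with abelian quotient. The Killing form of $\hg_\infty$ descends to a negative definite invariant form on $\kg^+$. It follows that $\kg^+=\hk\oplus\tg_1$ with $\tg_1$ central, $\Lambda(\vg)=0$ and $\Lambda(\vg^\perp)=\tg_1$. By assumption, $\tg_1\neq0$.

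Choose $X_0\in\vg^\perp$ such that $J=\Lambda X_0$ generates a dense subgroup of the torus $T_1=\overline{\exp\tg_1}$. Extend $J$ by zero on $\hk$. The derivations $\ad X_0$ of $\hg_i$ commute with $\hK$, vanish on $\hk$, preserve $\mg$, and converge to $J$. For each eigenvalue $a$ of $J$, let $J_i$ act as $a$ on the sum of the generalized eigenspaces of $\ad X_0$ with eigenvalues near $a$. Generalized eigenspaces of a derivation form a grading, so $J_i$ is a derivation of $\hg_i$ for large $i$. Its image lies in $[\hg_i,\hg_i]\subset\ggo$.

The spectral projections $E_a^i$ of $J_i$ converge to those of $J$, denoted $E_a$. After the $\hK$-equivariant change of basis $\sum_aE_aE_a^i\to I$, we may assume $J_i=J$. Then $T_1$ acts by automorphisms of $\hg_i$, and trivially on $\hg_i/\ggo$.

Put $\hK'=\hK T_1$ and write $\hk'=\hk\oplus\tg_2$ with $0\neq\tg_2\subset\Lie T_1$. Let $\hg_i'=\tg_2\ltimes\hg_i$, and let $\{X-C_iX:X\in\mg\}$ be the Killing-orthogonal complement of $\hk'$ in $\hg_i'$, where $C_i:\mg\to\hk'$. The limit $\tg_2\ltimes\hg_\infty$ is naturally isomorphic to $\hk'\ltimes\RR^n$, in which this complement consists of the translations. Therefore $C_i\to\Lambda$, and the sizes $s_i$ of the pairs $(\hg_i',\hK')$ tend to zero.

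The ideal $\ggo$ is now described by $A_i'=A_i+C_i$ modulo $\kg$. Let $\chi$ be a non-trivial character of $\hK'/K$. If $\chi$ is non-trivial on $\hK$, then $|d\chi\circ A_i'|\to\infty$. Otherwise $d\chi\circ A_i'\to d\chi\circ\Lambda\neq0$. Set $\sigma_i'=\max(\theta_i,s_i\sigma_i)$. As $\sigma_i'=o(\sigma_i)$, rescaling gives a model with group $\hK'$ for a subsequence of $((\sigma_i')^2g(t_i))$.

If $\sigma_i'/\theta_i$ has a bounded subsequence, we are done. Otherwise the new limit has size $1$, and we repeat the argument. The process stops because the dimension of the group increases.

(ii) Take $\hK=K$ and $A_i=0$, and let $\hg_i$ be $\ggo$ written in a $K$-equivariant $g(t_i)$-orthonormal frame. Let $\sigma_i$ be the maximum of its size and $\theta_i$. Along a subsequence, either $\sigma_i/\theta_i$ is bounded or (i) applies.
\end{proof}

\section{Unimodular transitive group}\label{secuni}

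We first fix the setting for this section and the next. Let $g(t)$, $t\geq1$, be a solution on a pair $(\ggo,K)$ such that
\begin{equation}\label{rates}
 C^{-1}\leq t\theta\leq C,\qquad th\leq C .
\end{equation}
Let $\ngo$ be a weighted ideal which is \emph{admissible}. By this we mean that $\tr(b\ad_\mg X)=\tr\ad X$ for all $X\in\mg$, and that $n-\dim\ngo\geq2$, with strict inequality if $\ggo$ is not unimodular. Put
\[
 \nu=\tr(I-b)=|I-b|^2,\qquad N=\nu-1 .
\]
Theorem \ref{lauret}(ii) gives $N\geq1$ and $N\geq b_r$, with $N>b_r$ in the non-unimodular case. Define $p$, $z$ and a length scale $\ell$ by
\[
 \nu p=\tr((I-b)L),\quad Nz=\tr(bL),\quad
 \ell^\nu=\vol(\mg/\ngo)\prod_j\vol(\ngo_j/\ngo_{j+1})^{1-b_j}.
\]
Then $\ell'=p\ell$ and $\theta=\nu p+Nz$. From $\theta'\leq-|L|^2\leq-\nu p^2$ we get
\begin{equation}\label{ltheta}
 (\log\ell\theta)'\leq Npz/\theta .
\end{equation}

For a symmetric endomorphism $F$ set $|F|_b^2=\sum_{i,j}|\beta_i-\beta_j|F_{ij}^2$, in an orthonormal eigenbasis of $b$. Thus $|F|_b^2\leq b_r|F|^2$. We have $b=\sum_j(b_j-b_{j-1})P_j$, where $b_0=0$ and $P_j$ is the orthogonal projection onto $\ngo_j$. Since $P_j'=2P_jL(I-P_j)$, equation \eqref{RXX} and admissibility give
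\begin{equation}\label{zeq}
 N(z'+\theta z)=h^2+\Sc,\qquad
 \Sc:=\tr(\R_\mg b)+|L|_b^2-\tr(\Ric^*b).
\end{equation}

\begin{proposition}\label{uni}
Suppose that $\ggo$ is unimodular, and let $\F=\ell\,(\theta+z)$. Then $\F$ is non-increasing. It is non-negative unless $\ell\theta\to0$. If it is constant on an interval, then the pair has a metric satisfying \eqref{soleq}.
\end{proposition}

\begin{proof}
Write $L=p(I-b)+F$ and $\E=|F|^2+\R(\partial_t,\partial_t)$, so that $\theta'=-\nu p^2-\E$. By \eqref{positive}, and by \eqref{E} applied to each $\ngo_j$, we have $\Sc\leq b_r\E\leq N\E$. Using \eqref{zeq},
\[
 \F'/\ell=-Nz^2-\E+\Sc/N\leq0 .
\]
If $\F$ becomes negative, then from that time on $z<-\theta$ and $p>\theta$. By \eqref{ltheta}, $(\log\ell\theta)'\leq-N\theta$, so $\ell\theta\to0$.

If $\F$ is constant on an interval, then $z=0$ there. Hence $\Sc=0$ by \eqref{zeq}, and so $\E=0$. Thus $\R=0$, $L=p(I-b)$ with $p>0$, $p'=-p^2$ and $b'=0$. Now \eqref{RXX} gives $\Ric=-Np^2(I-b)$.
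\end{proof}

\section{Non-unimodular transitive group}\label{secnonuni}

Assume now that $h>0$. The term $h^2$ in \eqref{zeq} destroys the preceding monotonicity. To compensate for it we use the mixed equation \eqref{R0X}.

Let $e=H/h$. The hyperplane $\mg_0=e^\perp$ does not depend on $t$, and it contains $\ngo$ and the image of $\mu$. Put $D=\ad_\mg e$ and $S=S(D)$. Then $Se=0$, $\tr S=\tr(bS)=h$ and $g(\Ric e,e)=-|S|^2$. Write $Le=\alpha e+\zeta$ with $\zeta\in\mg_0$, and let $L_0$ be the $\mg_0$-block of $L$. We have $h'=-\alpha h$ and $e'=-\alpha e-2\zeta$. Equations \eqref{R00}--\eqref{RXX} give
\begin{align*}
 \R(\partial_t,\partial_t)&=-\theta'-\alpha^2-2|\zeta|^2-|L_0|^2,\\
 \R(\partial_t,e)&=\la L_0,S\ra-h\alpha,\\
 \R(e,e)&=\alpha'+\theta\alpha+2|\zeta|^2-|S|^2 .
\end{align*}
For $\xi=\partial_t+ve$ with $|v|\leq1$, they combine to
\begin{equation}\label{boost}
\begin{split}
 \theta'-v^2(\alpha'+\theta\alpha)={}&-\alpha^2-2vh\alpha-|L_0-vS|^2\\
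 &-2(1-v^2)|\zeta|^2-\R(\xi,\xi).
\end{split}
\end{equation}

\begin{lemma}\label{null}
Let $\vartheta=\theta-\alpha-h$. Either $\vartheta>0$ for all $t$, or $\vartheta=0$ and $L_0=S$ for all large $t$.
\end{lemma}

\begin{proof}
Since $\vartheta=\tr(L_0-S)$, equation \eqref{boost} with $v=1$ gives
\[
 (h\vartheta)'\leq-h|L_0-S|^2\leq-\frac{(h\vartheta)^2}{(n-1)h}.
\]
As $h$ is bounded, a negative value of $h\vartheta$ would lead to blow-up in finite time. So $h\vartheta$ is non-negative and non-increasing, and the lemma follows.
\end{proof}

\begin{proposition}\label{nonuni}
Suppose that $\vartheta>0$, and let
\[
 \F=\ell\,\min_{|v|<1}\frac{\theta+z-v^2(\alpha+z)-vh}{(1-v^2)^{(\nu+1)/(2\nu)}} .
\]
Then $\F$ is non-increasing. It is non-negative unless $\ell\theta\to0$. If it is constant on an interval, then the pair has a metric satisfying \eqref{soleq}.
\end{proposition}

\begin{proof}
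Denote the numerator by $f$. It is positive at $v=\pm1$, so the minimum is attained and $\F$ is locally Lipschitz. At almost every time, $\F'$ is obtained by differentiating with a minimizing $v$ held fixed.

\emph{Step 1: monotonicity.} Put
\[
 w=\alpha+z,\qquad\Delta=\alpha-p,\qquad\eta=h/N,\qquad\varepsilon=\eta-vw .
\]
On $\mg_0$ we have $|I-b|^2=N$ and $S\perp I-b$. So there is an orthogonal decomposition $L_0-vS=y(I-b)+F$ on $\mg_0$, with $y=p-\Delta/N$. Note that $\alpha^2+Ny^2=\nu p^2+\nu\Delta^2/N$. Let
\[
 \E=|F|^2+2(1-v^2)|\zeta|^2+\R(\xi,\xi)\geq0 .
\]

We first estimate $\Sc$. Since $D$ preserves the flag, the terms of \eqref{positive} in which $e_i$ or $e_j$ equals $e$ add up to $|S|_b^2$. Hence $\tr(\Ric^*b)\geq|S|_b^2$. Since $\ngo\perp\xi$, condition \eqref{E} gives $(1-v^2)\tr(\R_\mg b)\leq b_r\R(\xi,\xi)$. Finally, $|L|_b^2\leq|L_0|_b^2+2b_r|\zeta|^2$ and
\[
 (1-v^2)\big(|L_0|_b^2-|S|_b^2\big)=|L_0-vS|_b^2-|S-vL_0|_b^2 ,
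\]
where $|L_0-vS|_b=|F|_b$. Together these yield
\begin{equation}\label{source}
 (1-v^2)\Sc\leq b_r\E-|S-vL_0|_b^2 .
\end{equation}

By \eqref{boost}, \eqref{zeq} and $h'=-\alpha h$,
\[
 \partial_tf=v^2\theta\alpha-vh\alpha-\nu p^2-\tfrac\nu N\Delta^2-\E
 +(1-v^2)\big(N\eta^2-\theta z+\tfrac1N\Sc\big).
\]
Add $pf$ and use $\theta=\nu p+Nz$ and $\theta-p=N(w-\Delta)$. The result is
\begin{equation}\label{df}
\begin{split}
 \ell^{-1}\partial_t(\ell f)={}&N(\varepsilon^2+v\Delta\varepsilon)-\tfrac\nu N\Delta^2\\
 &-N(z-v\eta)^2-\E+\tfrac1N(1-v^2)\Sc .
\end{split}
\end{equation}
A minimizing $v$ satisfies $\nu(1-v^2)(2vw+h)=(\nu+1)vf$. Substituting
\[
 f=\nu(1-v^2)w-\nu\Delta-Nv\varepsilon,\qquad 2vw+h=(\nu+1)vw+N\varepsilon,
\]
this condition becomes
\begin{equation}\label{crit}
 N(\nu+v^2)\,\varepsilon=-\nu(\nu+1)\,v\Delta .
\end{equation}
We insert \eqref{crit} and \eqref{source} in \eqref{df}, and use the identity
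\[
 \nu(\nu+1)^2v^2-(\nu^2-1)v^2(\nu+v^2)-(\nu+v^2)^2=-\nu^2(1-v^2)^2 .
\]
We obtain
\begin{equation}\label{dissipation}
\begin{split}
 \ell^{-1}\partial_t(\ell f)\leq{}&-\frac{\nu^3(1-v^2)^2}{N(\nu+v^2)^2}\,\Delta^2-N(z-v\eta)^2\\
 &-\Big(1-\frac{b_r}N\Big)\E-\frac1N|S-vL_0|_b^2 .
\end{split}
\end{equation}
Hence $\F'\leq0$.

\emph{Step 2: the sign.} We have $f=(1-v^2)w+(\theta-\alpha-vh)>(1-v^2)w$. If $\F$ becomes negative, then $\alpha<-z$ from that time on. By \eqref{ltheta},
\[
 \big(\log(\ell\theta h^{-N/\nu})\big)'\leq\frac{Npz}\theta-\frac{Nz}\nu=-\frac{N^2z^2}{\nu\theta}\leq0 .
\]
Since $h\to0$, it follows that $\ell\theta\to0$.

\emph{Step 3: rigidity.} Suppose that $\F$ is constant on an interval. All terms in \eqref{dissipation} vanish almost everywhere on it. As $b_r<N$, we get $\E=0$. Thus $\R=0$ and the solution is smooth there. Using also \eqref{crit} and \eqref{df}, we find
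\[
 \Delta=\varepsilon=\Sc=0,\qquad z=v\eta,\qquad L=p(I-b)+vS,\qquad|S|_b=0 .
\]
So $D$ and $L$ commute with $b$, and $b'=0$. Moreover,
\[
 \eta=vw,\qquad z=v^2w,\qquad p=(1-v^2)w,\qquad\theta=(\nu-v^2)w ,
\]
and in particular $w,p>0$. Equation \eqref{zeq} now gives $z'=-pz$, and we also have $\eta'=-p\eta$. Hence $v$ is constant and $p'=-p^2$.

From $e'=-pe$ we get $D'=-pD$ and $(D^t)'=-pD^t+2[D^t,L]$. Therefore $S'=-pS-\frac v2[D,D^t]$. Since $v(\theta-p)=h$, we obtain
\[
 L'+\theta L=c(I-b)+hS-\tfrac{v^2}2[D,D^t],\qquad c=Npw>0 .
\]
By \eqref{RXX}, $\Ric^*=-c(I-b)+\frac{v^2}2[D,D^t]$.

Finally, change the metric on $\RR e$ alone, so that $\sqrt{1-v^2}\,e$ becomes a unit vector. By \eqref{ric}, the linear form $g(\Ric^*e,\cdot)$ is unchanged. On $\mg_0$, only the summand $\frac12[D,D^t]$ of $\Ric^*$ changes, and it is multiplied by $1-v^2$. The new metric thus satisfies $\Ric^*=-c(I-b)+cv^2P_H$.
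\end{proof}

\section{Proof of the main theorems}\label{proofs}

We argue by contradiction for Theorem \ref{thmB}. After passing to the universal cover, and reversing and translating time, we have a smooth solution $g(t)$, $t\geq1$, on a pair $(\ggo,K)$. Here $\ggo$ is the Lie algebra of the group of common isometries of the $g(t)$. By Lemma \ref{topology}, our assumption is that
\begin{equation}\label{bad}
 \dim[\kg,\kg]\neq\kappa(\ggo).
\end{equation}
The metrics are not flat, so $\theta>0$. By Propositions \ref{enlarge}(ii) and \ref{limit}, every sequence of times has a subsequence along which $\theta'/\theta^2$ and $h/\theta$ are bounded. These functions are therefore bounded. Together with $\theta'\leq-\theta^2/n$, this gives \eqref{rates}. In particular, we may use the scale $1/t_i$ in place of $\theta_i$ in Proposition \ref{enlarge}.

\subsection{Blow-downs and the reductive quotient}

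Let $\ggo_1=\ggo/\rad\ggo$, with adjoint group $G_1$. Let $\omega$ be the map on $\ggo$ whose components are the real parts of the traces of $\ad X$ on the composition factors of the $\ggo$-module $\ggo\otimes\mathbb C$. Let $\ag$ be its image. Note that $\tr\ad$ factors through $\omega$. We obtain a surjective homomorphism $\pi:\ggo\to\qg=\ggo_1\oplus\ag$.

Put $Q=G_1\times\ag$, and let $K_0\subset G_1$ be the image of $K$. Fix a Haar measure on $Q$ and push it forward to $Q/K_0$. Each $g(t)$ induces a quotient metric on $Q/K_0$. We define
\[
 \Omega(t)=\text{the measure of a ball of radius $t$ in this metric.}
\]
We stress that the measure does not depend on $t$.

A \emph{blow-down} is a sequence $t_i\to\infty$ of powers of $2$, together with a model for $(t_i^{-2}g(t_i))$. We always pass to a subsequence for which the objects introduced below have constant dimension and converge. In particular $t_i^{-2}g(t_is)$ converges to a solution $g_\infty(s)$, $s\geq1$, which satisfies \eqref{rates}. Let $\|\cdot\|_s$ be the Euclidean norm on $\hk\oplus\mg$ given by the orthogonal sum of the standard inner product on $\hk\subset\mathfrak{so}(n)$ and $s^{-2}g_\infty(s)$. Let $\vol_s$ denote the corresponding volumes.

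The group $\hK$ acts on $\ggo$ by automorphisms. Being connected, it acts on $\ggo_1$ through a compact subgroup $K_i\subset G_1$, and it fixes $\omega$, whose components are permuted by automorphisms. Thus $\pi$ extends to a homomorphism $\pi_i:\hg_i\to\qg$ whose $\ag$-component $\omega_i$ vanishes on $\hk$. The $\omega_i$ are uniformly bounded. Indeed, $\ad(X+A_i(X))$ is the sum of a bounded operator and a skew-symmetric one, so its eigenvalues have bounded real parts.

Consider the torus $T_i=K_i/K_0$ and the group $Q_i=Q\times T_i$, with $K_i$ embedded diagonally. Then $Q_i/K_i=Q/K_0$. We normalize the Haar measure of $Q_i$ by giving $T_i$ mass one. There is a surjective homomorphism $\hg_i\to\Lie Q_i$ which equals $\pi$ on $\ggo$ and is induced by $\hK\to K_i\subset Q_i$ on $\hk$. The quotient of $\|\cdot\|_1$ defines a left-invariant metric on $Q_i$.

Let $\Gamma_i\subset\Lie T_i$ be the kernel of the exponential map. We may assume that the first $d$ successive minima of this lattice tend to zero and that the others are bounded away from zero. Let $Z_i$ be the span of $d$ independent lattice vectors whose lengths tend to zero, and let $\rg_i\subset\hg_i$ be its preimage. Put
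\[
 \rg=\lim\rg_i,\qquad\sg=\lim\ker\pi_i .
\]
Then $\rg\subset\sg$ are solvable ideals of $\hg_\infty$, on which $\tr\ad$ vanishes. The quotient $\hg_\infty/\rg$ is unimodular, being a limit of reductive algebras. Moreover,
\begin{equation}\label{codim}
 \dim\hg_\infty/(\hk+\rg)\geq\dim G_1/K_i+\dim\ag\geq2+\dim\ag .
\end{equation}
For the second inequality, note that a compact subgroup of $G_1$ cannot have codimension one, since an invariant complement would be central. If $K_i=G_1$, then $\ggo_1$ is compact and isomorphic to $[\hk,\hk]=[\kg,\kg]$, contrary to \eqref{bad}.

\begin{lemma}\label{Omega}
The function $\Omega$ is bounded on the powers of $2$. For a blow-down, let $V_i$ be the ratio of Riemannian measure to Haar measure on $Q_i/\exp Z_i$. Then $\Omega(t_i)V_i$ is bounded above and away from zero.
\end{lemma}

\begin{proof}
The groups $Q_i$ and their quotients have bounded brackets, hence bounded curvature. By volume comparison, balls of any two fixed radii have comparable measures. The maps from $Q_i$ to $Q_i/K_i$ and to $Q_i/\exp Z_i$ preserve measure, and they are Riemannian submersions with fibres of bounded diameter. The metric on $Q_i/K_i$ agrees with the one induced by $t_i^{-2}g(t_i)$ up to a factor $1+o(1)$. So $\Omega(t_i)$ is comparable to the Haar measure of a ball of any fixed radius in $Q_i$, or in $Q_i/\exp Z_i$.

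The Lie exponential of the latter group is injective on a ball of fixed radius. Indeed, if $X,X'$ are short and $\exp X=\exp X'$, then $\ad X=\ad X'$. Hence $X-X'$ is central and lies in the image of $\Gamma_i$, whose non-zero vectors have length bounded away from zero. The Jacobian of the exponential is comparable to $1$ on such a ball. This proves the second claim.

The measure of the unit ball in $Q_i$ is at most that of the unit ball in $Q=Q_i/T_i$, which has bounded Riemannian volume. Consider the sum of the Killing form of $\ggo_1$ and a fixed inner product on $\ag$. It is a fixed non-degenerate form on $\qg$, and it is bounded in the quotient norms because the brackets and the $\omega_i$ are. Taking determinants, the ratio of Riemannian measure to Haar measure on $Q$ is bounded away from zero. So $\Omega(t_i)$ is bounded. Since every sequence of powers of $2$ tending to infinity contains a blow-down, the first claim follows.
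\end{proof}

\subsection{Choice of the blow-down}

Call a blow-down \emph{persistent} if for each $a\in\NN$ one has $\Omega(2^at_i)\leq2\Omega(t_i)$ for all large $i$. Persistent blow-downs exist by Lemma \ref{Omega}: choose $t_i\geq2^i$ with $\Omega(t_i)\geq\frac12\sup_{a\geq i}\Omega(2^a)$.

The \emph{type} of a blow-down is the triple $(\dim\hK,d,\iota)$, where $\iota=1$ if $\hg_\infty$ is unimodular and $\iota=0$ otherwise. There are finitely many types. A persistent blow-down is \emph{maximal} if its type is lexicographically largest among persistent blow-downs.

\begin{lemma}\label{second}
For a maximal blow-down there is a sequence $s_j\to\infty$ such that:
\begin{itemize}
\item[(i)] the bracket of $\hg_\infty$ is bounded in the norms $\|\cdot\|_{s_j}$;
\item[(ii)] $\vol_{s_j}(\hg_\infty/\rg)$ is bounded away from zero;
\item[(iii)] in $\hK$-equivariant $\|\cdot\|_{s_j}$-orthonormal frames of $\mg$, the data $\hg_\infty$, $\sg$ and $s_j^{-2}g_\infty(s_js)$ converge to the limit data $\hg_*$, $\sg_*$ and $g_*(s)$ of another maximal blow-down.
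\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\Omega(2^at_i)/\Omega(t_i)\to\Omega_\infty(2^a)\leq2$ for every $a$. These limits are positive by volume comparison. Choose powers $s_j\to\infty$ of $2$ with $\Omega_\infty(2^as_j)\leq\frac32\Omega_\infty(s_j)$ for all $a\in\NN$. Let $\sigma_j$ be the maximum of $1$ and the size of $\hg_\infty$ in the norm $\|\cdot\|_{s_j}$. Choose $i=i(j)\geq j$ so large that, with $t_j'=s_jt_i$ and measuring in $\|\cdot\|_{s_j}$:
\begin{itemize}
\item $\Omega(t_j')\leq2\Omega(t_i)$, and $\Omega(2^at_j')\leq2\Omega(t_j')$ for $a\leq j$;
\item the bracket of $\hg_i$, the subspace $\ker\pi_i$, and the rescaled solution on $[s_j,js_j]$ are within $1/j$ of their limits;
\item $\vol_{s_j}(\hg_i/\rg_i)/\vol_1(\hg_i/\rg_i)$ is within a factor $2$ of its limit;
\item the $d$ lattice vectors spanning $Z_i$ have length at most $1/j$;
\item $|d\chi\circ A_i|\geq j\sigma_j$ for the first $j$ non-trivial characters of $\hK/K$, in some fixed enumeration.
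\end{itemize}
A subsequence of $(\sigma_j^2(t_j')^{-2}g(t_j'))$ then has a model with group $\hK$. If $\sigma_j$ were unbounded, Proposition \ref{enlarge}(i) would give a persistent blow-down with a larger group. This proves (i).

So a subsequence of $(t_j')$ is a persistent blow-down with group $\hK$. Its numbers $d$ and $\iota$ are at least the previous ones, so by maximality they are equal. This proves (iii), and shows that the new blow-down has the same subspaces $Z_{i(j)}$. Applying Lemma \ref{Omega} to both blow-downs, we see that $\vol_{s_j}(\hg_\infty/\rg)$ is comparable to $\Omega(t_{i(j)})/\Omega(t_j')\geq\frac12$. This proves (ii).
\end{proof}

\begin{lemma}\label{notnull}
If the limit of a maximal blow-down is not unimodular, then $\vartheta>0$ along $g_\infty$.
\end{lemma}

\begin{proof}
Otherwise $L_0=S$ and $\theta=\alpha+h$ for large $s$, by Lemma \ref{null}. The projection $\rg_\mg$ of $\rg$ to $\mg$ lies in $\mg_0$ and is $D$-invariant. Since $[e,\hk]=0$ and $\hg_\infty/\rg$ is unimodular, $\tr D|_{\rg_\mg}=h$. So the $g_\infty(s)$-volume of $\mg/\rg_\mg$ has logarithmic derivative $\theta-h=\alpha$, and is proportional to $1/h$. From $\theta'\leq-\alpha^2$ we get
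\[
 (\theta/h)'\leq\alpha(\theta-\alpha)/h=\alpha=(\log(1/h))'.
\]
As $s\theta\geq C^{-1}$, this implies $1/h=O(s^2)$.

Now $\ag\neq0$, so $\dim\mg/\rg_\mg\geq3$ by \eqref{codim}. Also $\vol_s((\hk+\rg)/\rg)$ is bounded, because the norm on $\hk$ is fixed. Hence $\vol_s(\hg_\infty/\rg)=O(s^{-3}/h)\to0$, contradicting Lemma \ref{second}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take a maximal blow-down, and $s_j$ as in Lemma \ref{second}.

\emph{Step 1: the second limit satisfies \eqref{soleq}.} Let $\ngo$ be the nilradical of $\rg$, with the weights of Theorem \ref{lauret}. It is a weighted ideal of $\hg_\infty$. Since $[\hg_\infty,\rg]\subset\ngo$ and $\hg_\infty/\rg$ is unimodular,
\[
 \tr(b\ad_\mg X)=\tr\ad X|_\ngo=\tr\ad X .
\]
In view of \eqref{codim}, $\ngo$ is admissible. Up to a constant factor,
\[
 (\ell(s)/s)^\nu=\vol_s(\hg_\infty/\rg)\cdot\vol_s(\rg/\ngo)\cdot\prod_l\vol_s(\ngo_l/\ngo_{l+1})^{1-b_l}.
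\]
Each of the three factors is bounded away from zero along $s_j$. For the first this is Lemma \ref{second}(ii), and for the third it follows from Lemma \ref{second}(i) and Theorem \ref{lauret}(iv). For the second, Lie's theorem shows that the spectral radius of $\ad X|_\rg$ defines a fixed norm on $\rg/\ngo$. By Lemma \ref{second}(i), this norm is at most a constant times the quotient of $\|\cdot\|_{s_j}$.

Thus $\ell(s_j)\geq cs_j$ for some $c>0$. Let $\F$ be the quantity of Proposition \ref{uni} or \ref{nonuni}, which is defined by Lemma \ref{notnull}. It is non-increasing and non-negative, so
\begin{equation}\label{cauchy}
 \frac{s_j}{\ell(s_j)}\big(\F(s_j)-\F(2s_j)\big)\to0 .
\end{equation}
By \eqref{constraint} and \eqref{RXX}, the solutions $s_j^{-2}g_\infty(s_js)$ are bounded in $C^{1,1}$ on $[1,2]$, so they converge to $g_*$ in $C^1$. The flags subconverge to an admissible weighted ideal $\ngo_*\subset\sg_*$. The two blow-downs have the same type, and Lemma \ref{notnull} applies to both. Hence the expression in \eqref{cauchy} converges to $\F_*(1)-\F_*(2)$, where $\F_*$ is the monotone quantity of $g_*$, normalized by $\ell(1)=1$. So $\F_*$ is constant on $[1,2]$.

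Proposition \ref{soliton} therefore applies to $(\hg_*,\hK)$. In particular,
\begin{equation}\label{end}
 \hg_*=\ug\ltimes\ngo_*,\qquad\dim[\kg,\kg]=\dim[\hk,\hk]=\kappa(\hg_*).
\end{equation}

\emph{Step 2: the Levi factor survives.} From now on $\hg_i$, $\pi_i$ and $\omega_i$ refer to the second blow-down. Let $\omega_*=\lim\omega_i$ and $\rg'=\lim\rad\hg_i$. Then $\rg'$ is a solvable ideal containing $\sg_*$, we have $\dim\rg'=\dim\sg_*+\dim\ag$, and $\omega_*$ vanishes on $\sg_*$.

Let $Z\in\zg(\ug)$ with $\omega_*(Z)=0$. We claim that $Z\in\sg_*$. View $Z$ as an element of $\hg_i$, and let $Y_i$ be its image in $\ggo_1$. Since $\hg_*/\rg'$ is a quotient of $\ug$, the element $Z$ acts trivially on it. So the eigenvalues of $\ad Y_i$ tend to zero.

On a composition factor of $\hg_i\otimes\mathbb C$, the operator $\ad Z$ has the form $\rho(Y_i)+\chi(Z)I$. Here $\rho$ is a representation of $\ggo_1$ of bounded dimension, and $\chi$ is a character of $\hg_i$. The weights of $\rho$ are bounded rational combinations of roots, so the eigenvalues of $\rho(Y_i)$ tend to zero. The real part of $\chi$ vanishes on $\hk$, and on $\ggo$ it is a bounded multiple of a component of $\omega$. So $\operatorname{Re}\chi(Z)\to0$ as well. Thus $\ad Z$ has imaginary spectrum in $\hg_*$, and $Z\in\hk$ by Proposition \ref{soliton}(ii).

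The operator $\ad Z$ is then semisimple and independent of $i$. The eigenvalues of $\ad Y_i$ lie in a finite set and tend to zero, so $Y_i=0$ for large $i$. Hence $\pi_i(Z)=0$, which proves the claim.

Since $\rad\hg_*=\zg(\ug)\oplus\ngo_*$, the claim shows that $\rad\hg_*\cap\ker\omega_*\subset\sg_*$. Thus
\[
 \dim\rad\hg_*\leq\dim\sg_*+\dim\ag=\dim\rg',
\]
and $\hg_*/\rg'$ is semisimple. It is a limit of Lie algebras isomorphic to $\ggo_1$. By the rigidity of semisimple Lie algebras, it is itself isomorphic to $\ggo_1$. So $\kappa(\hg_*)=\kappa(\ggo)$, and \eqref{end} contradicts \eqref{bad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
In vacuum, \eqref{RXX} is an analytic ordinary differential equation, and $\theta'=-|L|^2$. Suppose that $\theta$ stays bounded near a finite endpoint. Then $|L|^2$ is integrable, so $g(t)$ stays in a compact set, and $L$ is bounded by \eqref{constraint}. The solution therefore extends.

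In case (i), both endpoints are finite by Theorem \ref{thmB}, so $\theta\to\mp\infty$ as $t\to t_\pm$. Being analytic and monotone, $\theta$ is strictly decreasing.

In case (ii), all homogeneous metrics on $M$ have $\scal\leq0$ \cite{BB}. Then \eqref{constraint} gives $|\theta'|\leq\theta^2$. So either $\theta\equiv0$ and the solution is static and flat, or $\theta$ never vanishes. In the latter case we orient time so that $\theta>0$. Then $\theta$ is bounded towards the future, and $t_+=\infty$.
\end{proof}

\end{document}
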